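\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\QDM}{\mathrm{QDM}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\llangle}{\langle\!\langle}
\newcommand{\rrangle}{\rangle\!\rangle}

\begin{document}

\title{The full quantum cohomology of a Hamiltonian fibration\\ with semisimple base or fiber}
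\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

Let $P\to B$ be a Hamiltonian fibration with closed fiber $M$. We describe the big quantum cohomology of $P$, with all curve classes counted, when one of $B$ and $M$ has semisimple quantum cohomology. If $B$ does, then the quantum cohomology of $P$ is a product of copies of that of $M$. In particular, for every Hamiltonian fibration over $S^2$ it is a product of two copies, centered at points whose leading terms are given by square roots of the Seidel element. This answers a question of McDuff. If $M$ is semisimple, then the quantum $D$-module of $P$ is a sum of copies of that of $B$. This extends the Iritani--Koto theorem on projective bundles to all such fibers and to the symplectic category. No group action is used. The proofs rescale the Leray filtration and show that the resulting degeneration is trivial.

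\medskip
\noindent AMS classification: 53D45, 53D35, 14N35.

\noindent Key words: quantum cohomology, Hamiltonian fibration, Seidel element, $F$-manifold, quantum $D$-module.

\section{Main results}

\subsection{Fibrations over $S^2$}

Throughout, $(M,\om)$ and $(B,\om_B)$ are closed connected symplectic manifolds, and
$$\pi:P\to B$$
is a smooth fibration with fiber $M$ and structure group $\Ham(M,\om)$. If $u_P\in H^2(P;\mathbf R)$ is the coupling class, then $P$ has symplectic forms in the classes $u_P+\kappa\pi^*[\om_B]$, $\kappa\gg0$, all in one deformation class.

When $B=S^2$, McDuff [Mc], extending [Sd] and [LMP], proved that the rational cohomology of $P$ is additively that of a product. She then asked [Mc, \S1.3] how far the full quantum cohomology of $P$ is determined by that of $M$ and by the Seidel element $\rho$ of the clutching loop. Our first theorem answers this in terms of the big quantum cohomology of $M$.

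Let $\La$ be the field of series $\sum c_iT^{\lambda_i}$ with $c_i\in\mathbf C$ and $\lambda_i\to\infty$ in $\mathbf R$. It is algebraically closed. Let $\La_+$ consist of the series with all $\lambda_i>0$. We write $|a|$ for {\em half} the degree of a cohomology class $a$. Odd classes have odd coordinates, and we suppress Koszul signs. The big quantum product and the Euler field of $M$ at $t=\sum t_\al a_\al\in H^*(M)$ are
$$
(a\star_t a',a'')=\sum_{d,k}\frac{T^{\om(d)}}{k!}\langle a,a',a'',t,\dots,t\rangle_{d},\qquad
E_M=c_1(M)+\sum_\al(1-|a_\al|)\,t_\al a_\al ,
$$
where $t$ is inserted $k$ times in a genus zero invariant. We write $A_t$ for the algebra $(H^*(M),\star_t)$. Thus $A_0$ is the small quantum ring.

For $P$ we give a curve class $d$ the weight $T^{u_P(d)}Q^{\pi_*d}$, and we write $\langle\cdots\rangle^P_\be\in\La$ for the coefficient of $Q^\be$. Here $\be$ runs over the monoid in $H_2(B;\Z)$ generated by the holomorphic spheres for a fixed tame $J_B$. The ring of all formal sums of the $Q^\be$ is denoted $\La[[Q]]$.

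By the {\em big quantum cohomology at a point} $t$ we mean the formal neighborhood of $t$ in the cohomology, with the quantum product on its tangent spaces and with its Euler field. This is an $F$-manifold with Euler field [He]. An {\em isomorphism} is an invertible formal map whose differential preserves the product and the Euler field. It need not preserve the flat metric.

\begin{thm}\label{sphere}
Let $P\to\CP^m$ be any Hamiltonian fibration. Let $\rho\in A_0^\times$ be the Seidel element of its restriction to a line, and let $\rho^{1/(m+1)}\in A_0$ be any root of $\rho$. Put $\eps=Q^{1/(m+1)}$ and $\zeta=e^{2\pi i/(m+1)}$. Over $\La((\eps))$, the big quantum cohomology of $P$ at $0$ is isomorphic to the product of the big quantum cohomologies of $M$ at $m+1$ points
$$
\si_j=(m+1)\,\zeta^j\rho^{1/(m+1)}\,\eps+O(\eps^2)\ \in\ H^{ev}(M;\La[[\eps]]),\qquad 0\le j\le m .
$$
In particular, for $B=S^2$ the small quantum ring of $P$ is
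$$
QH(P)\cong A_{\si_+}\times A_{\si_-},\qquad \si_\pm=\pm2\sqrt{Q\rho}+O(Q),
$$
and $c_1(P)$ corresponds to $(E_M(\si_+),E_M(\si_-))$.
\end{thm}

So the pieces from which the quantum cohomology of $P$ is built depend only on $M$. The loop affects only the position of the origin in them, and $\rho$ gives this position to first order.

For $P=S^2\times M$ the quantum ring was computed in [KM] and [Mc, Prop.~1.11]. When the loop is a circle action one can use equivariant localization, as in [Gi], and this has been carried out for toric fibers in [Br], [Ko]. Theorem \ref{sphere} assumes nothing about $M$ or about the loop. Loops that are not homotopic to circle actions exist already for $M=S^2\times S^2$ [Mc, Example~2.7].

\subsection{Semisimple bases}

Call $M$ {\em semisimple} if $A_{t_0}$ is a product of fields for some $t_0\in H^{ev}(M;\La_+)$. Equivalently, $M$ has no odd cohomology and the discriminant of its big quantum product is a nonzero power series. Examples are Grassmannians, toric manifolds and their point blow-ups [Ba], [U]; for flag varieties see [LLYZ].

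Let $B$ be semisimple with $H_2(B;\Z)$ torsion free. Choose a homogeneous basis $b_j$ of $H^*(B)$ with coordinates $y_j$, and write $c_1(\be)$ for the value of $c_1(B)$ on $\be$. Let $K$ be an algebraic closure of the fraction field of the domain $\La[[Q,y]]$. We expand the quantum product of $P$ at the point
\begin{equation}\label{point}
\mathbf p:\qquad Q^\be\mapsto\eps^{c_1(\be)}Q^\be,\qquad \tau=\sum_j\eps^{1-|b_j|}\,y_j\,\pi^*b_j\ \in H^*(P).
\end{equation}
We will see that all its Taylor coefficients at $\mathbf p$ lie in $K((\eps))$. Since $Q$ and $y$ are independent variables, these coefficients retain every invariant that enters the quantum product of $P$.

\begin{thm}\label{base}
Let $B$ be semisimple with $H_2(B;\Z)$ torsion free, and let $P\to B$ be a Hamiltonian fibration with arbitrary fiber $M$. Over $K((\eps))$, the big quantum cohomology of $P$ at $\mathbf p$ is isomorphic to the product of the big quantum cohomologies of $M$ at $r=\dim H^*(B)$ points $\si_1,\dots,\si_r\in\eps H^{ev}(M;K[[\eps]])$.
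\end{thm}

\subsection{Semisimple fibers}

When the fiber is semisimple we can also decompose the quantum differential equation. The {\em quantum $D$-module} $\QDM(P)$ at a point $\tau_0$ is the module $H^*(P)\otimes\La[[Q,\tau-\tau_0,z]]$ with the flat connection
$$
\p_v+z^{-1}v\star_\tau,\qquad D\cdot Q\p_Q+z^{-1}\pi^*D\star_\tau,\qquad z\p_z-z^{-1}E_P\star_\tau+\mu
$$
and the flat pairing $(f(-z),g(z))$. Here $v\in H^*(P)$, $D\in H^2(B)$, $(D\cdot Q\p_Q)Q^\be=D(\be)Q^\be$, and $\mu(v)=(|v|-\frac12\dim_{\mathbf C}P)v$. The definition of $\QDM(B)$ is the same, with $B$ in place of $P$.

Say that $P$ is {\em c-split} if $H^*(P;\mathbf Q)\to H^*(M;\mathbf Q)$ is onto. This holds whenever $B$ or $M$ is semisimple (Lemma \ref{csplit}). In the c-split case we fix a degree preserving linear extension $a\mapsto\tilde a$ with $\tilde1=1$. Counting sections with insertions of $\tilde t$ then gives a Seidel element $S_\be(t)\in A_t^\times$ for each $\be\in H_2(B;\Z)$; see \S4.1.

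\begin{thm}\label{fiber}
Let $A_{t_0}$ be a product of fields, with characters $\chi_1,\dots,\chi_N:A_{t_0}\to\La$. Let $P\to B$ be a Hamiltonian fibration with fiber $M$ over an arbitrary closed symplectic base. Write $\QDM_i(B)$ for $\QDM(B)$ with $Q^\be$ replaced by $\chi_i(S_\be(t_0))\,Q^\be$. Then there are a formal map
$$
(\si_1,\dots,\si_N):(H^*(P),\tilde t_0)\to H^*(B)^N
$$
over $\La[[Q]]$, with invertible Jacobian, and an isomorphism
$$
\QDM(P)\ \cong\ \bigoplus_{i=1}^N\si_i^*\,\QDM_i(B)
$$
that preserves connections and pairings. At $Q=0$ the point $\si_i(\tilde t_0)$ lies in $H^0(B)\oplus H^{\ge4}(B)$.
\end{thm}

The last statement and the dimension axiom ensure that the pullbacks are defined. Setting $z=0$, we see that $(\si_i)$ is an isomorphism of big quantum cohomologies.

For the projectivization of an algebraic vector bundle over a smooth projective variety, such a decomposition is the theorem of Iritani and Koto [IK]. It is one of the two decomposition theorems underlying the birational invariants of [KKPY]. For split toric bundles see [Br], [Ko]. The proofs in these papers go through mirror theorems and torus actions, and they give more explicit formulas than ours. Theorem \ref{fiber} applies to any semisimple fiber, and it needs neither a complex structure nor a finite dimensional structure group.

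\begin{cor}\label{ss}
Suppose that $H_2(B;\Z)$ is torsion free and that one of $B$, $M$ is semisimple. Then $P$ is semisimple if and only if the other one is.
\end{cor}

\subsection{The product formula}

The geometric input consists of the next three propositions, which are proved in \S4. From now on $m=\dim_{\mathbf C}B$, and $\iota:H^*(M)\to H^*(P)$ is the pushforward from a fiber. Double brackets denote the sum over $k$ of the invariants with $k$ further insertions of $\tilde t$, divided by $k!$. The parameter $t$ may be formal or lie in $H^{ev}(M;\La_+)$. If $P$ is not known to be c-split, we take $t=0$.

\begin{prop}\label{seidel}
The map $\be\mapsto S_\be(t)$ is a homomorphism $H_2(B;\Z)\to A_t^\times$.
\end{prop}

\begin{prop}\label{product}
Let $n\ge3$. Let $b_1,\dots,b_n\in H^*(B)$ be homogeneous, and let $\gamma_i\in H^*(P)$ restrict to $a_i\in H^*(M)$. Put $\delta=m-3+n+c_1(\be)$. Then
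$$
\llangle\pi^*b_1\,\gamma_1,\dots,\pi^*b_n\,\gamma_n\rrangle^P_\be=
\begin{cases}
0&\text{if }\sum|b_i|>\delta,\\[2pt]
\langle b_1,\dots,b_n\rangle^B_\be\;\big(a_1\star_t\cdots\star_ta_n,\,S_\be(t)\big)&\text{if }\sum|b_i|=\delta.
\end{cases}
$$
If $b_i=\pt$, the $i$th insertion may be replaced by $\iota(a_i)$ for an arbitrary $a_i\in H^*(M)$.
\end{prop}

\begin{prop}\label{vertical}
The $n$-point invariants with $\be=0$ are given by cohomology classes on the $n$-fold fiber product $P\times_B\cdots\times_BP$, one for each $d\in H_2(M;\Z)$. These classes commute with pullback of the fibration by smooth maps between closed symplectic bases. Over a point they are the Gromov--Witten classes of $M$. In particular, at $Q=0$ the quantum product of $P$ is $H^*(B)$-bilinear.
\end{prop}

Proposition \ref{seidel} is due to Seidel and McDuff for $t=0$, and to Fukaya--Oh--Ohta--Ono [FOOO] with bulk. Proposition \ref{vertical} concerns the parametrized invariants of [LO]. A formula like that of Proposition \ref{product} was proposed in [LM] and proved by Hyvrier [Hy] under positivity and irreducibility hypotheses; see also [BPX].

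Proposition \ref{product} gives only the leading term of the quantum product with respect to the Leray filtration. The main point of this paper is that the other terms can be removed by a change of coordinates. Rescaling the filtration gives a family of products depending on a parameter $\eps$, in which $\eps=0$ is the leading term. Because the rescaling is the flow of the Euler field of the base, the quantum connection extends in the $\eps$ direction. On a summand that belongs to a one dimensional factor of the quantum cohomology of $B$ or $M$, we use this connection to trivialize the family.

\medskip
\noindent{\bf Final remarks.} Passing to a limit in which a quantum product splits is an idea used by Bayer [Ba] for blow-ups. The way we absorb a parameter into the coordinates comes from the unfolding theorem of Hertling and Manin [HM].

It is natural to expect a K\"unneth theorem for all Hamiltonian fibrations, but we prove nothing of this kind when neither $B$ nor $M$ is semisimple. We also do not know whether Theorems \ref{sphere} and \ref{base} lift to quantum $D$-modules, and we do not treat higher genus.

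\section{Proof of Theorems 1.1 and 1.2}

In this section and the next we assume Propositions \ref{seidel}--\ref{vertical}.

\subsection{Additive splitting}

\begin{lemma}\label{csplit}
If $B$ or $M$ is semisimple, then $P$ is c-split.
\end{lemma}

\begin{proof}
First let $B$ be semisimple. We argue as in [LM] and [Hy]. The quantum square of the point class of $B$ is nonzero, so some invariant $\langle\pt,\pt,b_3,\dots,b_n\rangle^B_\be$ with $n\ge3$ is nonzero. By Proposition \ref{product} with $t=0$, the invariant $\langle\iota a,\iota a',\pi^*b_3,\dots,\pi^*b_n\rangle^P_\be$ is a nonzero multiple of $(a\star_0a',S_\be(0))$. This pairing of $a$ with $a'$ is nondegenerate, because $S_\be(0)$ is a unit. Hence $\iota$ is injective, and its transpose $H^*(P)\to H^*(M)$ is onto.

Now let $M$ be semisimple; compare [LO], [Ke]. Suppose that the Leray--Serre spectral sequence has a first nonzero differential. On $H^*(M)$ it has the form $a\mapsto\sum c_i\otimes\theta_i(a)$, with linearly independent $c_i\in H^*(B)$ and $\theta_i\ne0$. In the spectral sequence of a fiber product, the corresponding differential acts on $H^*(M)^{\otimes n}$ by the Leibniz rule. It kills the diagonal class and, by Proposition \ref{vertical}, all the Gromov--Witten classes. Hence the linear vector field $v(t)=\theta_1t$ preserves the pairing and the product $\star_t$.

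Over the algebraic closure of the fraction field of $\La[[t]]$, the idempotents $e_j$ form a basis of commuting vector fields [He]. Since $v$ preserves the product, $[v,e_j]=0$. Therefore the coefficients in $v=\sum v_je_j$ are constant. They are the eigenvalues of $v\star_t$, so the characteristic polynomial of $v\star_t$ does not depend on $t$. As $v(0)=0$, all $v_j$ vanish. This contradicts $\theta_1\neq0$.
\end{proof}

\subsection{The rescaled product}

Assume from now on that $B$ or $M$ is semisimple. Choose homogeneous bases $b_j$ of $H^*(B)$ and $a_\al$ of $H^*(M)$ with $b_0=1$ and $a_0=1$. The classes
$$\phi_{j\al}=\pi^*b_j\cup\tilde a_\al$$
form a basis of $H^*(P)$, and we use it to identify $H^*(P)$ with $H^*(B)\otimes H^*(M)$. Define the operator $G$ by $G\phi_{j\al}=|b_j|\phi_{j\al}$. In the quantum product of $P$, substitute
\begin{equation}\label{subst}
Q^\be\mapsto\eps^{c_1(\be)}Q^\be,\qquad \tau=\tilde t+\sum_{j,\al}\eps^{1-|b_j|}\,x_{j\al}\phi_{j\al}.
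\end{equation}
The coordinates $t_\al$ and $x_{0\al}$ are deliberately redundant. Set
$$
\phi\circ\phi'=\eps^{G}\big(\eps^{-G}\phi\star_\tau\eps^{-G}\phi'\big),\qquad
(\phi,\phi')_\eps=\eps^m\big(\eps^{-G}\phi,\eps^{-G}\phi'\big).
$$

\begin{lemma}\label{rees}
The product $\circ$ and the pairing $(\,,)_\eps$ involve only nonnegative integer powers of $\eps$. At $\eps=0$ the pairing is the tensor product of those of $B$ and $M$. At $\eps=0$ the product $\circ$ is the $A_t$-bilinear product on $H^*(B)\otimes A_t$ obtained from the quantum product of $B$ by substituting $Q^\be S_\be(t)$ for $Q^\be$ and $\sum x_{j\al}\,b_j\otimes a_\al$ for the bulk parameter.
\end{lemma}

\begin{proof}
The number $(\phi_{j\al},\phi_{j'\al'})$ vanishes if $|b_j|+|b_{j'}|>m$, and it equals $(b_j,b_{j'})(a_\al,a_{\al'})$ if $|b_j|+|b_{j'}|=m$. This proves the claims about the pairing. In particular, the pairing stays nondegenerate at $\eps=0$.

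Now expand $(\phi\circ\phi',\phi'')_\eps$ in $Q$ and $x$. A term of degree $l$ in $x$ is a correlator $\llangle\cdots\rrangle_\be^P$ with $n=3+l$ basis elements as insertions. Let $b_{j_1},\dots,b_{j_n}$ be their base components. The term carries $\eps$ to the power
$$m+c_1(\be)+l-\sum|b_{j_i}|=\delta-\sum|b_{j_i}| .$$
By Proposition \ref{product}, the correlator vanishes when this exponent is negative, and it has the stated value when the exponent is zero. The exponents of nonzero terms are integers, because one of $B$, $M$ has only even cohomology and a nonzero correlator has an even number of odd insertions.
\end{proof}

Next we transport the usual identities for the quantum product. Put
$$
W=\pi^*c_1(B)+\sum(1-|b_j|)\,x_{j\al}\phi_{j\al},\qquad U=(\eps^GE_P)\circ .
$$
The class $\eps^GE_P$ has no negative powers of $\eps$, and at $\eps=0$ it equals $1\otimes E_M(t)$. Define an endomorphism valued $1$-form $C$ by
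\begin{equation}\label{C}
C(\p_{t_\al})=\phi_{0\al}\circ,\qquad C(\p_{x_{j\al}})=\eps\,\phi_{j\al}\circ,\qquad C(\eps\p_\eps)=\eps\,W\circ .
\end{equation}
This is the pullback under \eqref{subst} of the form $v\mapsto v\star_\tau$, conjugated by $\eps^G$. For the third formula we use the divisor equation, by which $c_1(B)\cdot Q\p_Q$ acts on the product as the derivative along $\pi^*c_1(B)$. The same conjugation turns the trivial connection into $d'=d-G\,d\eps/\eps$. The flatness of the quantum connection therefore says that $U$ and the values of $C$ commute with each other, and that
\begin{equation}\label{flat}
d'_vC(v')-d'_{v'}C(v)=C([v,v']),\qquad d'_vU=C(v)-[\mu,C(v)] .
\end{equation}
Here $v,v'$ are combinations of $\p_{t_\al}$, $\p_{x_{j\al}}$ and $\eps\p_\eps$.

\subsection{Removing the parameter}

Let $t$ be formal, and replace $x$ by $y\otimes1+x$ in \eqref{subst}. By Lemma \ref{rees}, the product $\circ$ is then defined on
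$$\Hh=H^*(P)\otimes\Oo,\qquad \Oo=K[[\eps,t,x]].$$
At $t=0$, and after inverting $\eps$, the $x_{j\al}$ are rescaled linear coordinates centered at the point $\mathbf p$ of \eqref{point}. This shows that the Taylor coefficients at $\mathbf p$ lie in $K((\eps))$.

\begin{prop}\label{key}
Let $f\in\Hh$ be an idempotent such that the elements $f\circ\phi_{0\al}$ form an $\Oo$-basis of $f\circ\Hh$. Define $w_\al\in\Oo$ by $f\circ W=\sum w_\al\,f\circ\phi_{0\al}$. Then there is a series
$$\si=t+\eps\sum w_\al a_\al+O(\eps^2)\in H^*(M)\otimes\Oo$$
and an isomorphism of algebras $\Phi:f\circ\Hh\to A_\si\otimes\Oo$ with the following properties. For every vector field $v$ in the variables $t,x$,
$$\Phi(C(v)f)=v(\si),\qquad\text{and}\qquad\Phi(Uf)=E_M(\si).$$
\end{prop}

\begin{proof}
Let $F=f\circ$, let $w=\sum w_\al\p_{t_\al}$, and put $\xi=\eps\p_\eps-\eps w$. By \eqref{C},
\begin{equation}\label{kernel}
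F\,C(\xi)=C(\xi)\,F=0 .
\end{equation}
Let $\si$ be the solution of $\p_\eps\si=w(\si)$ with $\si|_{\eps=0}=t$. Then $(\eps,\si,x)$ is a coordinate system, and in these coordinates $\xi=\eps\p_\eps$. Let $\p_\al$ and $\p'_{j\al}$ be its coordinate vector fields along $\si_\al$ and $x_{j\al}$. They commute with $\xi$, and modulo $\eps$ they equal $\p_{t_\al}$ and $\p_{x_{j\al}}$.

Consider the operator $L=F\,d'_\xi$ on $F\Hh$. It satisfies $L(gs)=\xi(g)s+gL(s)$ for $g\in\Oo$. Let $v$ be one of the fields $\p_\al$, $\p'_{j\al}$. Since $F$ commutes with $C(v)$, \eqref{flat} gives on $F\Hh$
$$[L,C(v)]=F\,(d'_\xi C(v))\,F=F\,(d'_vC(\xi))\,F .$$
Differentiate $FC(\xi)=0$ along $v$ and multiply on the right by $F$. By \eqref{kernel}, the result is $F(d'_vC(\xi))F=0$. So $L$ commutes with $C(v)$. In the same way,
$$[L,U]=F\big(C(\xi)-[\mu,C(\xi)]\big)F=0 .$$

By hypothesis the operators $C(\p_\al)$ form a basis of the algebra $f\circ\Hh$, acting on itself. So on $F\Hh$ we can write
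$$
C(\p_\al)C(\p_{\al'})=\sum_\gamma c^\gamma_{\al\al'}C(\p_\gamma),\quad
U=\sum_\gamma e^\gamma C(\p_\gamma),\quad
C(\p'_{j\al})=\sum_\gamma g^\gamma_{j\al}C(\p_\gamma).
$$
Taking commutators with $L$ shows that $\xi$ kills all the coefficients $c$, $e$, $g$. As functions of $(\eps,\si,x)$ they are therefore independent of $\eps$, and we may compute them at $\eps=0$.

There $\si=t$, and $a\mapsto1\otimes a$ is an algebra map from $A_t$ by Lemma \ref{rees}. Hence the $c^\gamma_{\al\al'}$ are the structure constants of $A_\si$, and the $e^\gamma$ are the components of $E_M(\si)$. The $g^\gamma_{j\al}$ vanish, since $C(\p_{x_{j\al}})$ is divisible by $\eps$. So the map defined by $\Phi(C(\p_\al)f)=a_\al$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{base}]
Let $\mathcal A$ be the algebra $(\Hh,\circ)$ at $\eps=t=x=0$. By Lemma \ref{rees}, it is free of rank $r$ over $A_0\otimes K$. The quotient of $A_0$ by its nilradical is a product of copies of $\La$, one for each character $\chi:A_0\to\La$. The corresponding quotient of $\mathcal A$ is the quantum ring of $B$ over $K$ at the bulk parameter $y$, with $Q^\be$ replaced by $\chi(S_\be(0))Q^\be$.

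By Proposition \ref{seidel}, this replacement is an automorphism of $\La[[Q,y]]$. So the discriminant remains nonzero, and the quotient is isomorphic to $K^r$. Number its primitive idempotents in any way, add those with the same number over all $\chi$, and lift them, first through the nilradical and then to $\Oo$. We obtain orthogonal idempotents $f_1,\dots,f_r\in\Hh$ with sum $1$.

By Nakayama's lemma, the $f_i\circ\phi_{0\al}$ generate $f_i\circ\Hh$. There are $r\dim H^*(M)$ of these elements in all, which is the rank of $\Hh$. So each $f_i$ satisfies the hypothesis of Proposition \ref{key}. Let $\si_i$ and $\Phi_i$ be the resulting series and isomorphisms.

Set $t=0$ and invert $\eps$. Then $v\mapsto C(v)1$ identifies the algebra of vector fields in $x$, under the quantum product of $P$, with $(\Hh,\circ)$. It sends $E_P$ to $U1$. By Proposition \ref{key}, the differential of $(\si_1,\dots,\si_r)$ is the composite of this identification with $\bigoplus\Phi_i$. It is therefore invertible, and it preserves the product and the Euler field. Finally, $\si_i$ is divisible by $\eps$ at $t=0$.
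\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
For $B=\CP^m$ take $y=0$. The exponent computed in Lemma \ref{rees} shows that each monomial in $\eps,t,x$ occurs with only finitely many $\be$. We may therefore set $Q=1$ on the right side of \eqref{subst} and take $K=\La$. The Novikov variable of the base becomes $\eps^{m+1}$.

Let $h$ be the hyperplane class. Now $\mathcal A=A_0[h]/(h^{m+1}-\rho)$. The unit $\rho$ has an $(m+1)$st root, since $A_0$ is finite dimensional over an algebraically closed field of characteristic zero. The roots $\zeta^j\rho^{1/(m+1)}$ differ by units, so evaluation at them gives $\mathcal A\cong A_0^{m+1}$. Lift the corresponding idempotents to $f_j\in\Hh$, and conclude as before. At the origin $W=(m+1)h$, so $\sum w_\al a_\al=(m+1)\zeta^j\rho^{1/(m+1)}$. This gives the leading term of $\si_j$.
\end{proof}

\section{Proof of Theorem 1.3}

Now $M$ is semisimple and $B$ is arbitrary. We fix $t=t_0$ and write $A=A_{t_0}$. Let $e_1,\dots,e_N$ be the primitive idempotents of $A$, and put
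$$\Hh=H^*(P)\otimes\La[[Q,x,\eps,z]].$$

\subsection{Splitting the connection}

Pull back the quantum connection of $P$ by \eqref{subst} and by $z\mapsto\eps z$, and conjugate it by $\eps^G$. Add the constant $m/2$ to its $\eps\p_\eps$ component. This gives commuting operators on $\Hh[(\eps z)^{-1}]$:
\begin{equation}\label{conn}
\begin{aligned}
\nabla_{j\al}&=\p_{x_{j\al}}+z^{-1}\phi_{j\al}\circ, &
\nabla_z&=z\p_z+\mu-(\eps z)^{-1}U,\\
\nabla_D&=D\cdot Q\p_Q+z^{-1}\pi^*D\circ,\qquad &
\nabla_\eps&=\eps\p_\eps+\mu_M+z^{-1}W\circ-(\eps z)^{-1}U .
\end{aligned}
\end{equation}
Here $\mu_M=\mu-G+m/2$ multiplies $\phi_{j\al}$ by $|a_\al|-\frac12\dim_{\mathbf C}M$. The constant $m/2$ compensates for the factor $\eps^m$ in $(\,,)_\eps$, so the pairing $(f(-z),g(z))_\eps$ is flat.

Give $Q^\be$, $x_{j\al}$, $\eps$, $z$, $\phi_{j\al}$ the {\em weights} $c_1(\be)$, $1-|b_j|$, $-1$, $1$, $|b_j|$, respectively. Put $\vartheta=c_1(B)\cdot Q\p_Q+\sum(1-|b_j|)x_{j\al}\p_{x_{j\al}}$. Then $\nabla_\vartheta=\vartheta+z^{-1}W\circ$, and the operator that measures weight is
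\begin{equation}\label{weight}
z\p_z-\eps\p_\eps+\vartheta+G\;=\;\nabla_z-\nabla_\eps+\nabla_\vartheta+m/2 .
\end{equation}

Choose $a=\sum k_\al a_\al\in A$ so that the values $\chi_i(a)$ are distinct, and put $\Theta=z\sum k_\al\nabla_{0\al}$. The next lemma is the classical formal splitting argument; compare [HYZZ].

\begin{lemma}\label{split}
There is a unique decomposition $\Hh=\bigoplus\Nn_i$ into $\Theta$-invariant submodules such that $\Nn_i$ reduces to $H^*(B)\otimes e_i$ modulo the maximal ideal. It is orthogonal and is preserved by all the operators \eqref{conn}. Moreover $\Nn_i/\eps\Nn_i$ is spanned by $H^*(B)\otimes e_i$, and at $Q=0$ each $\Nn_i$ is an $H^*(B)$-submodule.
\end{lemma}

\begin{proof}
Filter the coefficient ring by giving $x$ and $\eps$ order $1$, $z$ order $2$, and $Q^\be$ order $\om_B(\be)$. By Lemma \ref{rees}, $\Theta$ is the sum of $C_0=\mathrm{id}\otimes(a\star_{t_0})$ and of terms that raise the order. The commutator with $C_0$ is invertible on off-diagonal blocks. So the off-diagonal part of $\Theta$ can be removed, order by order, by gauge transformations. This gives the $\Nn_i$.

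A linear map $\Nn_i\to\Nn_j$ with $i\ne j$ that commutes with $\Theta$ is zero, because its lowest order term commutes with $C_0$. This proves uniqueness. It also applies to the off-diagonal blocks of each operator $\eps z\nabla$, whose commutator with $\Theta$ is a multiple of $\Theta$. The same lowest order argument applies to the pairing between $\Nn_i$ and $\Nn_j$.

Finally, the argument works modulo $\eps$ and modulo $Q$. Modulo $\eps$, the projection $\mathrm{id}\otimes(e_i\star_{t_0})$ commutes with $\Theta$ by Lemma \ref{rees}. Modulo $Q$, multiplication by $\pi^*b$ commutes with $\Theta$ by Proposition \ref{vertical}.
\end{proof}

Fix $i$ and drop it from the notation. Put $\lambda=\chi(E_M(t_0))$ and $s_\be=\chi(S_\be(t_0))$. On $\Nn$ the operator $U-\lambda$ is divisible by $\eps$. We therefore define
$$\nabla'_z=\nabla_z+\lambda/(\eps z),\qquad\nabla'_\eps=\nabla_\eps+\lambda/(\eps z),$$
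and leave the other operators unchanged. The connection $\nabla'$ on $\Nn$ is flat, preserves the pairing, and satisfies \eqref{weight}. All its operators map $\Nn$ to $z^{-1}\Nn$.

Identify $\Nn/\eps\Nn$ with $H^*(B)\otimes\La[[Q,x,z]]$, and put
$$\ell(x)=\sum\chi(a_\al)\,x_{j\al}\,b_j .$$
By Lemma \ref{rees}, the operators $\nabla_{j\al}$ and $\nabla_D$ on $\Nn/\eps\Nn$ are those of $\ell^*\QDM_i(B)$. The pairing is that of $B$ multiplied by the nonzero constant $(e,e)$.

\subsection{The residue}

The operator $\nabla'_\eps$ induces a linear map $R:\Nn/\eps\Nn\to z^{-1}\Nn/\eps\Nn$, its residue along $\eps=0$. The map $R$ commutes with the other operators, has weight zero, and is skew for the pairing.

\begin{prop}\label{residue}
$R=0$.
\end{prop}

\begin{proof}
{\em Step 1: the value at $Q=0$.} At $Q=0$ the operator $\nabla'_\eps$ is $H^*(B)$-linear, by \eqref{conn} and Proposition \ref{vertical}. So $R|_{Q=0}$ is multiplication by an element of $z^{-1}H^*(B)\otimes\La[[x,z]]$. This element is independent of $x$, because $R$ commutes with the $\nabla_{j\al}$. Since it has weight zero, it equals $c+\Delta/z$ with $c\in\La$ and $\Delta\in H^2(B;\La)$. Skewness gives $c=0$.

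\smallskip
{\em Step 2: $\Delta=0$ when $B=S^2$.} Let $h$ be the point class, and write $\Delta=\kappa h$. At $x=\eps=0$ we have
$$\nabla_h=Q\p_Q+z^{-1}(h+sQJ).$$
Here $h$ acts by cup product, $J(h)=1$, $J(1)=0$, and $s=s_{[S^2]}\ne0$. Write $R=\kappa h/z+QR_1+O(Q^2)$. The coefficient of $Q$ in $[\nabla_h,R]=0$ is
$$(z+\mathrm{ad}\,h)R_1=-z^{-1}\kappa s\,[J,h].$$
Hence
$$R_1=-\kappa s\,z^{-2}[J,h]+\kappa s\,z^{-3}[h,[J,h]].$$
But $R$ has at most a simple pole in $z$, and $[J,h]\neq0$. So $\kappa=0$.

\smallskip
{\em Step 3: $\Delta=0$ in general.} To compute $\Delta$ it is enough to know $\Theta$ and $\nabla'_\eps$ at $Q=0$, with $x_{j\al}=0$ for $j\ne0$. In the difference $W\circ-\,U/\eps$ the terms $\pi^*c_1(B)$ cancel. So these two operators are built only from the invariants with $\be=0$, the classes $\tilde a_\al$, and the vertical first Chern class. By Proposition \ref{vertical} and the uniqueness in Lemma \ref{split}, it follows that $\Delta$ commutes with pullback of the fibration and of the classes $\tilde a_\al$.

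Represent $\be\in H_2(B;\Z)$ by a map $g:\Sigma\to B$ from a closed oriented surface. By Lemma \ref{surface} below, $g^*P$ with the classes $g^*\tilde a_\al$ is pulled back from a fibration over $S^2$. So $g^*\Delta=0$ by Step 2. As $\be$ is arbitrary, $\Delta=0$.

\smallskip
{\em Step 4.} We now know that $R|_{Q=0}=0$. Suppose that $R\ne0$, and let $Q^\be R_\be$ be a nonzero term with $\om_B(\be)$ minimal. Commutation with $\nabla_D$ for $D=[\om_B]$ gives $(z\,\om_B(\be)+\mathrm{ad}\,D)R_\be=0$. Since $\om_B(\be)>0$ and $\mathrm{ad}\,D$ is nilpotent, $R_\be=0$. This is a contradiction.
\end{proof}

The proposition has two consequences. First, $\nabla_{\p_\eps}=\eps^{-1}\nabla'_\eps$ maps $\Nn$ to $z^{-1}\Nn$. Second, \eqref{weight} shows that on $\Nn/\eps\Nn$
$$\nabla'_z=z\p_z+G-m/2-z^{-1}W\circ .$$
This is the $z$-component of $\ell^*\QDM_i(B)$. So $\Nn/\eps\Nn$ is $\ell^*\QDM_i(B)$ with its whole connection.

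\subsection{End of the proof}

On $\Nn/z\Nn$ the operator $z\nabla_{\p_\eps}$ is linear, and it commutes with the operators $\phi_{j0}\circ$. Let $\nu$ be the projection of $1\otimes e$ to $\Nn$. The elements $\phi_{j0}\circ\nu$ form a basis of $\Nn/z\Nn$, since they do so modulo the maximal ideal. An endomorphism that commutes with all $\phi_{j0}\circ$ is therefore determined by its value on $\nu$. Hence
$$z\nabla_{\p_\eps}\equiv\sum_jw_j\,\phi_{j0}\circ\pmod z$$
for unique $w_j\in\La[[Q,x,\eps]]$. Put $\xi=\p_\eps-\sum w_j\p_{x_{j0}}$. Then $\nabla'_\xi$ has no pole, that is, it maps $\Nn$ to $\Nn$.

Let $x'$ be the solution of $\xi(x')=0$ with $x'|_{\eps=0}=x$. In the coordinates $(Q,x',\eps,z)$ we have $\xi=\p_\eps$. Extend the basis $b_j\otimes e$ of $\Nn/\eps\Nn$ to the unique basis of $\Nn$ that is killed by $\nabla'_\xi$. By flatness, in this basis and these coordinates the connection matrices and the pairing are independent of $\eps$. Therefore
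\begin{equation}\label{iso}
(\Nn,\nabla')\cong(\ell\circ x')^*\QDM_i(B).
\end{equation}
Dividing the basis by a square root of $(e,e)$ makes \eqref{iso} an isometry.

It remains to set $\eps=1$. By \eqref{weight}, the submodule $\Nn$ is invariant under the weight operator. Each later step of the construction had a unique solution. So $w_j$, $x'$ and the new basis are homogeneous, and $x'_{j\al}$ has the weight of $x_{j\al}$. In a homogeneous series, each monomial in $Q,x,z$ occurs with at most one power of $\eps$. We can therefore put $\eps=1$ in $x'$, in the matrix formed by the new bases of all the $\Nn_i$, and in the inverse of that matrix.

At $\eps=1$ the module $(\Hh,\nabla)$ is $\QDM(P)$ at $\tilde t_0$. Replacing $\nabla'$ by $\nabla$ in \eqref{iso} amounts to translating the bulk parameter of $B$ by $\lambda\cdot1$. So we obtain the required isomorphism with
$$\si_i=\lambda_i\cdot1+(\ell_i\circ x'_i)|_{\eps=1}.$$

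Finally, set $Q=x=0$. The $b_j$-component of $\ell_i\circ x_i'$ is divisible by $\eps$ and has weight $1-|b_j|$. So it vanishes unless $|b_j|\ge2$. The derivative of this component with respect to $x_{j'\al}$ is a constant times $\eps^{|b_j|-|b_{j'}|}$, and it vanishes if the exponent is negative. The Jacobian of $(\si_1,\dots,\si_N)$ is thus block triangular. Its diagonal part is $(\ell_1,\dots,\ell_N)$, which is invertible because $(\chi_i):A\to\La^N$ is. This proves Theorem \ref{fiber}.\hfill$\Box$

\begin{proof}[Proof of Corollary \ref{ss}]
By Lemma \ref{csplit}, $P$ has no odd cohomology exactly when neither $B$ nor $M$ has any. By the divisor equation, the variables in $H^2$ already separate curve classes modulo torsion. So the vanishing of the discriminant does not depend on which of our weights are attached to these classes. Nor does it depend on the point at which the discriminant is expanded. Now apply Theorem \ref{base} or Theorem \ref{fiber}.
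\end{proof}

\section{The Gromov--Witten invariants of the fibration}

This section proves Propositions \ref{seidel}--\ref{vertical}. We define Gromov--Witten invariants by the global Kuranishi charts of [AMS1], [AMS2], [HS]. From these papers we use the construction of the charts, including its gluing theorem, and the independence of the virtual class from the choices made. The Kontsevich--Manin axioms are verified in [Hi].

\subsection{Seidel elements}

Choose a CW structure on $B$, and let $X=B^{(3)}/B^{(1)}$. Because $\Ham(M)$ is connected, the part of $P$ over $B^{(3)}$ is pulled back from a Hamiltonian fibration $P_X\to X$. The space $X$ is simply connected, and $H_2(B;\Z)$ injects into $H_2(X;\Z)=\pi_2(X)$. For $\be\in H_2(B;\Z)$, let $P_\be\to S^2$ be the pullback of $P_X$ by a sphere in the class $\be$. Let $h$ be the pullback to $P_\be$ of the point class of $S^2$.

If $P$ is c-split, we transfer the classes $\tilde a_\al$ to $P_\be$ as follows. Hamiltonian fibrations over complexes of dimension at most $3$ are c-split [LM, Theorem~1.14]. So we can choose extensions $a_\al^X$ of the $a_\al$ to $P_X$. Over $B^{(3)}$ we then have
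$$\tilde a_\al=a^X_\al+\sum_\gamma\pi^*c_{\al\gamma}\cup a_\gamma^X,\qquad c_{\al\gamma}\in H^{>0}(B^{(3)}).$$
On $P_\be$ we define $\tilde a_\al=a_\al^X+\sum c_{\al\gamma}(\be)\,h\cup a^X_\gamma$, where only the $c_{\al\gamma}$ of degree $2$ contribute.

\begin{lemma}\label{surface}
Let $g:\Sigma\to B$ be a map from a closed connected oriented surface that represents $\be$. Suppose that $\Sigma=S^2$ or that $H^{odd}(M)=0$. Then $g^*P$, with the classes $g^*\tilde a_\al$, is the pullback of $P_\be$, with the classes $\tilde a_\al$, by a map $\Sigma\to S^2$ of degree one.
\end{lemma}

\begin{proof}
We may assume that $g$ is cellular. Since $X$ is simply connected, the induced map $\Sigma\to X$ is homotopic to a degree one map to $S^2$ followed by a sphere in the class $\be$. This identifies the fibrations and the classes $a_\al^X$. Under either hypothesis, no $c_{\al\gamma}$ of degree $1$ contributes over $\Sigma$.
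\end{proof}

Write $\llangle\cdots\rrangle_1$ for the sum of the invariants of $P_\be$ over all section classes, weighted by the coupling class. Define $S_\be(t)$ by
$$(a,S_\be(t))=\llangle\iota a\rrangle_1\qquad\text{for all }a\in H^*(M).$$

\begin{proof}[Proof of Proposition \ref{seidel}]
For $t=0$ this is [Mc, Theorem~1.5], with the Novikov variables specialized to powers of $T$. Its proof [Mc, \S2.3.2] degenerates $P_{\be+\be'}$ to the union of $P_\be$ and $P_{\be'}$ along a fiber. The base of that degeneration retracts to $S^2\vee S^2$, which we map to $X$ by $\be\vee\be'$. Hence the classes $\tilde t$ on the three fibrations are restrictions of one class on the total space. The additional marked points are then distributed over the two components, and the same argument gives $S_{\be+\be'}(t)=S_\be(t)\star_tS_{\be'}(t)$. This version with bulk insertions is worked out in [FOOO]. In particular $S_0(t)$ is an idempotent. It equals $1$ at $t=0$, and hence for all $t$.
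\end{proof}

\subsection{Fibered charts}

We first recall the chart for $\overline{\mathcal M}_{0,n}(B,\be)$, $n\ge3$. Choose a Hermitian line bundle on $B$ whose curvature form tames $J_B$, and let $l$ be its degree on $\be$. On a stable map this bundle is holomorphic. A {\em frame}, that is, a basis of its sections, maps the domain to $\CP^l$.

Let $\Ff_B$ be the smooth variety of $n$-pointed genus zero stable maps of degree $l$ to $\CP^l$ whose image lies in no hyperplane. Let $\mathcal C_B$ be its universal curve, and let $\Gamma_B$ be the compact group of unitary changes of frame. The thickening $\Tt_B$ consists of a framed domain in $\Ff_B$, a map $f$ from this domain to $B$ with the same degrees on the components, and a vector $v_B$ in a finite dimensional representation $V_B$ of $\Gamma_B$. These are required to satisfy
$$\bar\p f+\nu_B(v_B)=0.$$
Here $\nu_B(v_B)$ is a $TB$-valued relative $(0,1)$-form on $\mathcal C_B\times B$ that depends linearly and equivariantly on $v_B$.

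A section $s_B$ of an equivariant bundle $\mathcal E_B$ records $v_B$ and the failure of the frame to be orthonormal. Thus $s_B^{-1}(0)/\Gamma_B=\overline{\mathcal M}_{0,n}(B,\be)$. Take $V_B$ so large that the linearized equation is surjective along $s_B^{-1}(0)$, and shrink $\Tt_B$ accordingly. Then $\Tt_B\to\Ff_B$ is a topological submersion, and $\Tt_B/\Gamma_B$ is an oriented rational homology manifold of dimension $\operatorname{rank}\mathcal E_B+2\delta$. The invariant $\langle b_1,\dots,b_n\rangle^B_\be$ is the integral of
\begin{equation}\label{Z}
Y=s_B^*\mathrm{Th}(\mathcal E_B)\cup\prod_i\ev_i^*b_i\ \in\ H_c^*(\Tt_B/\Gamma_B;\mathbf Q),
\end{equation}
where $\mathrm{Th}$ is the Thom class.

Now give $P$ a tame almost complex structure that is the sum of a vertical structure and the horizontal lift of $J_B$ for a Hamiltonian connection. Fix $d\in H_2(P;\Z)$ with $\pi_*d=\be$. We construct a chart for $\overline{\mathcal M}_{0,n+k}(P,d)$ that lies over the chart of the base.

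Frame each curve twice: once by the pullback of the line bundle on $B$, and once by a line bundle on $P$ whose curvature form tames the almost complex structure. Let $\Gamma'$ be the group of unitary changes of the second frame. The framed domains form a smooth open subset $\Ff$ of a space of genus zero stable maps to $\CP^l\times\CP^{l'}$. Forgetting the second factor and the last $k$ marked points gives a map $\Ff\to\Ff_B$. It is covered by a map $c:\mathcal C\to\mathcal C_B$ of universal curves that contracts the unstable components. Let $\Tt$ be the space of solutions of
\begin{equation}\label{thick}
\bar\p\hat f+\big(c^*\nu_B(v_B)\big)^{\rm hor}+\nu'(v')=0,
\end{equation}
where $\hat f$ is a map to $P$ and $\nu'(v')$ takes values in the {\em vertical} tangent bundle.

The linearization of \eqref{thick} is triangular with respect to the vertical and horizontal directions. Its horizontal part is the linearized operator of the base, extended over the contracted components. On those components the bundle is trivial, so they add no cokernel. The horizontal part is therefore surjective. We choose the space of vectors $v'$ so that the vertical part is surjective too. Then $\Tt$ is a thickening for $P$. Charts with two frames are the ones used in [AMS2] to compare different choices, and they give the same virtual class.

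On a component contracted by $c$, the map $\pi\circ\hat f$ is holomorphic and has degree zero, so it is constant. Hence $\pi\circ\hat f$ descends to a point of $\Tt_B$, and we get an equivariant map
$$q:\Tt\to\Tt_B .$$
We measure the orthonormality of the first frame on the contracted curve. The obstruction bundle and its section then split as $q^*\mathcal E_B\oplus\mathcal E'$ and $(q^*s_B,s')$. The map $q$ has the following two properties.

\begin{itemize}
\item[(a)] After $\Tt_B$ is shrunk, $q$ is proper on $(s')^{-1}(0)$.
\item[(b)] Over the open dense set of points of $\Tt_B$ with smooth domain, $q$ is a topological submersion. Its fiber over a map $f:S^2\to B$, together with $\mathcal E'$, $s'$ and $\Gamma'$, is a chart for the stable sections of $f^*P$ that represent $d$. Their first $n$ marked points lie over the marked points of $f$, and their last $k$ are free.
\end{itemize}

Property (a) is Gromov compactness for \eqref{thick} with $v'=0$ and $v_B$ small. For (b), fix $f$ and $v_B$. The horizontal part of \eqref{thick} then holds automatically. The vertical part is the thickened Cauchy--Riemann equation for sections of $f^*P$ with the pulled back connection. This equation is regular for each $f$ and depends smoothly on $f$. So the gluing theorem that makes a thickening a topological submersion applies with $f$ as an additional parameter.

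\begin{proof}[Proof of Proposition \ref{vertical}]
If $\be=0$, we take $V_B=0$ and $\Tt_B/\Gamma_B=\overline{\mathcal M}_{0,n}\times B$. Every solution of \eqref{thick} then lies in one fiber, so the evaluation map lands in the fiber product. The required class is Poincar\'e dual to the image of the virtual class. Since the vertical operator is surjective at each point of $B$, the thickening is a submersion over $B$. Its pullback by a smooth map to $B$ is a thickening for the pulled back fibration. This gives naturality, including the case of a point.
\end{proof}

\subsection{Proof of Proposition 1.6}

In the chart of \S4.2, the invariant of class $d$ with $k$ insertions of $\tilde t$ is
$$
\int_{\Tt/(\Gamma_B\times\Gamma')}q^*Y\ \cup\ (s')^*\mathrm{Th}(\mathcal E')\ \cup\ \prod_{i\le n}\ev_i^*\gamma_i\ \cup\prod_{i>n}\ev_i^*\tilde t ,
$$
with $Y$ as in \eqref{Z}. By (a), this expression depends only on the compactly supported class $Y$. If $\sum|b_i|>\delta$, the degree of $Y$ exceeds the dimension of $\Tt_B/\Gamma_B$. Then $Y=0$, and the invariant vanishes.

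If $\sum|b_i|=\delta$, then $Y$ has top degree. It is therefore a finite combination of point classes, whose coefficients add up to $\langle b_1,\dots,b_n\rangle_\be^B$. We may place these points in the dense set where the domain is smooth. There the isotropy is trivial, since $n\ge3$. By (b), each point $f$ contributes the count of sections of $f^*P$ with constraints $a_1,\dots,a_n$ in the fibers over $n$ fixed points, and with $k$ free constraints $f^*\tilde t$.

Sum over $d$ and $k$. By Lemma \ref{surface} and deformation invariance, the resulting count does not depend on $f$. Call it $I(a_1,\dots,a_n)$. We have shown that the correlator in Proposition \ref{product} equals
$$\langle b_1,\dots,b_n\rangle^B_\be\;I(a_1,\dots,a_n).$$

Suppose next that some insertion is $\iota(a_i)$. Write it as $\pi^*b_i\cup a_i$, where $b_i$ is a point class supported in a ball over which $P$ is trivialized. Then $Y$ is compactly supported in the open set where $\ev_i$ lands in that ball. The same argument applies on this open set.

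It remains to compute $I$. Apply what we have just proved to $P_\be\to S^2$, with all $b_i=\pt$. Since $\langle\pt,\dots,\pt\rangle^{S^2}_{[S^2]}=1$, this gives
$$I(a_1,\dots,a_n)=\llangle\iota a_1,\dots,\iota a_n\rrangle_1 .$$
We use this formula to define $I$ for all $n\ge1$. As $\iota1=h$, the divisor equation gives $I(1,a_1,\dots,a_n)=I(a_1,\dots,a_n)$.

Let $\star_V$ be the part of the quantum product of $P_\be$ that comes from curves in fibers. By Proposition \ref{vertical}, the corresponding invariants vanish when two insertions are in the image of $\iota$, and $\iota a\star_V\tilde a'=\iota(a\star_ta')$. Here $\tilde a'$ is any extension of $a'$ to $P_\be$; such extensions exist by [Mc, Theorem~1.1]. Now take the part of degree one over $S^2$ in the WDVV equation
$$(\iota a_1\star\tilde a_2,\ h\star\iota a_3)=(\iota a_1\star h,\ \tilde a_2\star\iota a_3),$$
and differentiate it in the directions $\iota a_4,\dots,\iota a_n$. On each side only one term survives, and we obtain
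$$I(a_1\star_ta_2,\,a_3,\,a_4,\dots)=I(a_1,\,a_2\star_ta_3,\,a_4,\dots).$$
With $a_1=1$, this allows us to replace any two arguments of $I$ by their product. Hence
$$I(a_1,\dots,a_n)=I(a_1\star_t\cdots\star_ta_n)=(a_1\star_t\cdots\star_ta_n,\,S_\be(t)).$$
This proves Proposition \ref{product}, and with it all the results of \S1.\hfill$\Box$

\section*{References}
\begingroup\parindent0pt\parskip4pt

[AMS1] M. Abouzaid, M. McLean and I. Smith, Complex cobordism, Hamiltonian loops and global Kuranishi charts, arXiv:2110.14320.

[AMS2] M. Abouzaid, M. McLean and I. Smith, Gromov--Witten invariants in complex and Morava-local $K$-theories, arXiv:2307.01883.

[BPX] S. Bai, D. Pomerleano and G. Xu, Cohomological splitting over rationally connected bases, arXiv:2406.00931.

[Ba] A. Bayer, Semisimple quantum cohomology and blow-ups, {\it Int. Math. Res. Not.} (2004).

[Br] J. Brown, Gromov--Witten invariants of toric fibrations, {\it Int. Math. Res. Not.} (2014).

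[FOOO] K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, Spectral invariants with bulk, quasimorphisms and Lagrangian Floer theory, arXiv:1105.5123.

[Gi] A. Givental, Equivariant Gromov--Witten invariants, {\it Int. Math. Res. Not.} (1996), 613--663.

[He] C. Hertling, {\it Frobenius manifolds and moduli spaces for singularities}, Cambridge University Press (2002).

[HM] C. Hertling and Yu. Manin, Unfoldings of meromorphic connections and a construction of Frobenius manifolds, in {\it Frobenius manifolds}, Vieweg (2004).

[HYZZ] T. Hinault, T. Y. Yu, C. Zhang and S. Zhang, Decomposition and framing of F-bundles and applications to quantum cohomology, arXiv:2411.02266.

[Hi] A. Hirschi, Properties of Gromov--Witten invariants defined via global Kuranishi charts, arXiv:2312.03625.

[HS] A. Hirschi and M. Swaminathan, Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory, arXiv:2212.11797.

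[Hy] C. Hyvrier, A product formula for Gromov--Witten invariants, arXiv:0904.1492.

[IK] H. Iritani and Y. Koto, Quantum cohomology of projective bundles, arXiv:2307.03696.

[KKPY] L. Katzarkov, M. Kontsevich, T. Pantev and T. Y. Yu, Birational invariants from Hodge structures and quantum multiplication, arXiv:2508.05105.

[Ke] J. K\c edra, Restrictions on symplectic fibrations, arXiv:math/0203232.

[KM] M. Kontsevich and Yu. Manin, Quantum cohomology of a product, {\it Invent. Math.} {\bf 124} (1996).

[Ko] Y. Koto, Convergence and analytic decomposition of quantum cohomology of toric bundles, arXiv:2204.06473.

[LM] F. Lalonde and D. McDuff, Symplectic structures on fiber bundles, {\it Topology} {\bf 42} (2003); arXiv:math/0010275.

[LMP] F. Lalonde, D. McDuff and L. Polterovich, Topological rigidity of Hamiltonian loops and quantum homology, {\it Invent. Math.} {\bf 135} (1999).

[LO] H.-V. L\^e and K. Ono, Parameterized Gromov--Witten invariants and topology of symplectomorphism groups, {\it Adv. Stud. Pure Math.} {\bf 52} (2008).

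[LLYZ] C. Li, Z. Liu, T. Y. Yu and C. Zhang, Convergence and semisimplicity of big quantum cohomology of flag varieties, arXiv:2610.28418.

[Mc] D. McDuff, Quantum homology of fibrations over $S^2$, {\it Internat. J. Math.} {\bf 11} (2000); arXiv:math/9905092.

[Sd] P. Seidel, $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings, {\it Geom. Funct. Anal.} {\bf 7} (1997), 1046--1095.

[U] M. Usher, Deformed Hamiltonian Floer theory, capacity estimates, and Calabi quasimorphisms, arXiv:1006.5390.

\endgroup
\end{document}
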